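\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\Oo}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Extension theorems and the Monge-Amp\`ere measure]{An Ohsawa-Takegoshi theorem for the Monge-Amp\`ere measure and sharp entropy bounds for Bergman kernels}
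\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $L^2$-extension theorem from finite subschemes in which the geometry enters only through the Monge-Amp\`ere measure of the weight. It holds for every plurisubharmonic weight on every Stein or projective manifold. There are two main applications. The first is a family of sharp universal bounds for the entropy and the $L^p$-norms of Bergman kernels, attained by projective space, $\C^n$ and the ball. The second is an $L^p$-extension theorem with optimal constant which assumes only a lower bound for the determinant of the curvature. We also show that, among complete K\"ahler metrics, equality in the entropy bound at one point characterizes flat $\C^n$.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the volume form of the curvature is enough to control minimal $L^2$-extensions, with sharp constants. The extension theorem of Ohsawa-Takegoshi \cite{OT} received its optimal constant from B\l ocki \cite{Bl2} and Guan-Zhou \cite{GZ}. Berndtsson-Lempert \cite{BL} derived that constant from Berndtsson's convexity theorem \cite{B1}. Building on \cite{B2}, Nguyen-Wang \cite{NW} turned the method into a monotonicity theorem which contains both the sharp extension theorem and the sharp strong openness theorem. In all of these results one has to supply a global function with prescribed poles whose complex Hessian is controlled in every direction, and the estimate depends on that function.

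The semiclassical picture suggests that much less should be needed. It predicts that a Bergman kernel, or coherent state, occupies one unit of Monge-Amp\`ere volume, however degenerate or anisotropic the curvature may be. We prove that one half of this prediction is an exact inequality. Here is the simplest case. Let $\phi$ be any plurisubharmonic function on any pseudoconvex domain $\Omega\subset\C^n$, and let $K$ be the Bergman kernel for the weight $e^{-\phi}$. If $K(x,x)>0$, then the probability density $b(z):=|K(z,x)|^2e^{-\phi(z)}/K(x,x)$ satisfies
\begin{equation}\label{eq:intro}
\int_\Omega b\,\log\frac{\det(\phi_{j\bar k})}{\pi^n\,b}\,dV\leq n,
\end{equation}
with equality for $\phi=|z|^2$ on $\C^n$. Berndtsson's theorem is the complex counterpart of Pr\'ekopa's theorem. In the same sense, \eqref{eq:intro} is the complex counterpart of the functional affine isoperimetric inequality of \cite{AKSW}. Our main theorem (Theorem A) is the extension theorem behind \eqref{eq:intro}. It gives a one-parameter family of sharp inequalities (Theorem B), whose endpoint contains Fujita's volume bound for K\"ahler-Einstein Fano manifolds. It also gives an extension theorem with optimal constant under the single hypothesis $\det(\phi_{j\bar k})\geq1$ (Theorem C).

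The paper is organized as follows. In section 2 we state Theorem A, deduce Theorems B and C, and compare them with earlier work. In section 3 we prove Theorem A, assuming a lemma on plurisubharmonic envelopes. That lemma is proved in section 4. Section 5 treats the equality case of \eqref{eq:intro}, and subschemes of positive dimension in projective manifolds.

\section{The main theorem and applications}

\subsection{Monge-Amp\`ere measures and the main theorem}

We write psh for plurisubharmonic, $dV$ for Lebesgue measure, and $dd^c=\frac{i}{2\pi}\partial\dbar$, so that $(dd^c\log|z|^2)^n=\delta_0$. Let $X$ be a connected complex manifold of dimension $n$. Let $(L,e^{-\phi})$ be a line bundle over $X$ whose local weights $\phi$ are psh, possibly singular. For a section $g$ of $K_X+L$ put
$$
\nu_g:=i^{n^2}g\wedge\bar g\,e^{-\phi},\qquad \|g\|^2:=\nu_g(X).
$$
Let $(\phi_{j\bar k})$ be the density of the absolutely continuous part of the complex Hessian of $\phi$. The measure
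$$
m=m_\phi:=\pi^{-n}\det(\phi_{j\bar k})\,dV
$$
does not depend on the coordinates. It equals $(dd^c\phi)^n/n!$ when $\phi$ is smooth.

\begin{definition}
The concentration function of $g$ is
$$
C_g(v):=\sup\left\{\int_X\chi\,d\nu_g:\ \chi \text{ measurable},\ 0\leq\chi\leq1,\ \int_X\chi\,dm\leq v\right\},\qquad v\geq0 .
$$
\end{definition}

Let $Z\subset X$ be a finite set. We assume throughout that
\begin{equation}\label{eq:S}
\text{$X\setminus Y$ is Stein for some closed analytic subset $Y\subsetneq X$ with $Y\cap Z=\emptyset$.}
\end{equation}
This holds for all $Z$ if $X$ is Stein or projective. Let $G$ be a psh function defined \emph{only near $Z$} and locally bounded outside $Z$. Let $\I(G)$ be the sheaf of holomorphic germs $f$ with $|f|^2e^{-G}$ locally integrable, extended by $\Oo_X$ away from $Z$. We assume that $\I(G)\neq\Oo_X$, and we put
$$
N:=n^{-n}\,(dd^cG)^n(Z)>0 .
$$
If $G=n\log|z-x|^2$ near each $x\in Z$, then $\I(G)$ is the ideal of $Z$ and $N$ is the number of points. More generally, let $\mathfrak a$ be an ideal of finite colength, and let $|\mathfrak a|^2$ be the sum of the squared moduli of local generators. For $G=n\log|\mathfrak a|^2$, Skoda's theorem gives $\I(G)\subset\mathfrak a$, and $N$ is the Hilbert-Samuel multiplicity of $\mathfrak a$. So all finite subschemes are covered. The minimal $L^2$-integral of a holomorphic section $g$ is
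$$
\|[g]\|^2:=\inf\left\{\|f\|^2:\ f-g\in H^0(X,\Oo(K_X+L)\otimes\I(G))\right\}.
$$
By Montel's theorem it is attained whenever it is finite.

\begin{thmA}
For every $g\in H^0(X,\Oo(K_X+L)\otimes\I(\phi))$ and every $t>0$,
\begin{equation}\label{eq:A}
\|[g]\|^2\leq t\int_0^\infty e^{t(n-s)}\,C_g\Big(\frac{Ns^n}{n!}\Big)\,ds .
\end{equation}
\end{thmA}

The section $g$ need not have finite norm. The right-hand side depends only on $n$, $N$, $t$ and on how $\nu_g$ is distributed relative to $m$. The proof is given in section 3. We first record a more familiar form of the estimate.

\begin{corollary}\label{co:holder}
Let $g$ be as in Theorem A, and suppose that $\nu_g=u\,m$. Then for $0<\theta\leq1$,
$$
\|[g]\|^2\leq(e^nN)^{\theta}\,\|u\|_{L^{1/(1-\theta)}(m)} .
$$
\end{corollary}

\begin{proof}
Let $u^*$ be the decreasing rearrangement of $u$ with respect to $m$, so that $C_g(v)\leq\int_0^vu^*$. Put $s(v):=(n!\,v/N)^{1/n}$. By \eqref{eq:A} with $t=\theta$ and Fubini's theorem,
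$$
\|[g]\|^2\leq e^{n\theta}\int_0^\infty u^*(v)\,e^{-\theta s(v)}\,dv .
$$
Now apply H\"older's inequality, and note that $\int_0^\infty e^{-s(v)}dv=N$.
\end{proof}

\subsection{Sharp entropy and $L^p$ bounds for minimal extensions}

We call a holomorphic section $F$ a \emph{normalized minimal extension} if $\|F\|=\|[F]\|=1$. The main example is the normalized Bergman kernel at a point, for which $N=1$. Any unit vector in the span of the Bergman kernels at $N$ points is another example.

Given $F$ with $\|F\|=1$, let $u\in[0,\infty]$ be the density of $\nu_F$ divided by the density of $m$. The R\'enyi entropies of $F$ are
$$
H_q(F):=\frac1{1-q}\log\int_Xu^{q-1}\,d\nu_F,\qquad H_1(F):=-\int_X\log u\,d\nu_F,
$$
and $H_\infty(F):=-\log\|u\|_{L^\infty(\nu_F)}$. One should think of $e^{H_q(F)}$ as the Monge-Amp\`ere volume occupied by $F$. For $q<1$ the first integral equals $\int u^q\,dm$, so an upper bound for $H_q$ is an $L^{2q}$-estimate for $F$.

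For $n/(n+1)<q\leq\infty$ with $q\neq1$, put $a:=1/(q-1)$, $b:=a+n+1$, and
$$
M_{n,q}:=\frac{b^n}{(a+1)\cdots(a+n)}\Big(\frac b{a+1}\Big)^a .
$$
Thus $M_{n,\infty}=(n+1)^n/n!$. We put $M_{n,1}:=e^n$, which is the limit as $q\to1$.

\begin{thmB}
Every normalized minimal extension $F$ satisfies
\begin{equation}\label{eq:moment}
\int_0^\infty\Big(1-C_F\Big(\frac{Ns^n}{n!}\Big)\Big)\,ds\leq n
\end{equation}
and
\begin{equation}\label{eq:B}
e^{H_q(F)}\leq N\,M_{n,q}\qquad\text{for all }\ \frac n{n+1}<q\leq\infty .
\end{equation}
Equality holds in \eqref{eq:B} for the Bergman kernel at the origin in each of the following cases:
\begin{enumerate}
\item $q>1$ and $\phi=b\log(1+|z|^2/b)$ on $\C^n$ (the Fubini-Study metric);
\item $q=1$ and $\phi=|z|^2$ on $\C^n$;
\item $q<1$ and $\phi=b\log(1+|z|^2/b)$ on the ball $|z|^2<-b$ (the hyperbolic metric).
\end{enumerate}
For $0<q\leq n/(n+1)$ there is no bound for $H_q(F)$ in terms of $n$, $q$ and $N$.
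\end{thmB}

\begin{proof}
Dividing $m$ by $N$ lowers each $H_q$ by $\log N$. So we may take $N=1$ in the computations below.

\smallskip
\emph{Step 1: proof of \eqref{eq:moment}.} Theorem A with $g=F$ can be written as
$$
\int_0^\infty e^{-ts}\big(1-C_F(s^n/n!)\big)\,ds\leq\frac{1-e^{-nt}}t .
$$
Let $t\to0$.

\smallskip
\emph{Step 2: a dual form.} Suppose that $0\leq\chi\leq1$ and $\int\chi\,dm\leq v$. For every $y\geq0$ we have $\int(1-\chi)\,d\nu_F+yv\geq\int((1-\chi)u+\chi y)\,dm$. Hence
\begin{equation}\label{eq:dual}
1-C_F(v)\geq\int_X\min\{u,y\}\,dm-yv .
\end{equation}
Let $\sigma\geq0$ satisfy $\int_0^\infty\sigma(s)s^n\,ds=n!$. We insert $v=s^n/n!$ and $y=\sigma(s)$ in \eqref{eq:dual} and integrate. By \eqref{eq:moment},
\begin{equation}\label{eq:Psi}
\int_X\Psi(u)\,dm\leq n+1,\qquad \Psi(u):=\int_0^\infty\min\{u,\sigma(s)\}\,ds=\int_0^u|\{\sigma>y\}|\,dy .
\end{equation}

\smallskip
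\emph{Step 3: proof of \eqref{eq:B}.} For $q=1$ take $\sigma(s)=e^{-s}$. Then
\begin{equation}\label{eq:Psi1}
\Psi(u)=u(1-\log u)\ \text{ for }u\leq1,\qquad \Psi(u)=1>u(1-\log u)\ \text{ for }u>1 .
\end{equation}
By \eqref{eq:Psi}, the positive part of $-\log u$ is $\nu_F$-integrable, so $H_1(F)\in[-\infty,\infty)$ is well defined. If $\nu_F(u=\infty)>0$, then $H_q(F)=-\infty$ for all $q\geq1$. Thus for $q\geq1$ we may assume that $\int u\,dm=1$. Now \eqref{eq:Psi} gives $1+H_1(F)\leq n+1$.

Next let $q\neq1,\infty$. Then $a,b>0$ if $q>1$, and $a,b<0$ if $q<1$. Take
$$
\sigma(s):=c\,\max\{1-s/b,0\}^a,\qquad c:=(a+1)\cdots(a+n)/b^n .
$$
With $d\kappa:=s^{n-1}ds/(n-1)!$, the Beta integral gives
$$
\int_0^\infty\sigma\,d\kappa=1,\qquad\int_0^\infty s\sigma\,d\kappa=n,\qquad\int_0^\infty\sigma^q\,d\kappa=c^{q-1}\,\frac{a+1}b=M_{n,q}^{1-q}.
$$
Since $|\{\sigma>y\}|\geq b(1-(y/c)^{q-1})$, we have $\Psi(u)\geq bu-\frac bqc^{1-q}u^q$. Also $b\int u\,dm\geq b$ in both cases. Therefore \eqref{eq:Psi} gives
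$$
b\,c^{1-q}\int_Xu^q\,dm\geq q(b-n-1)=a+1 .
$$
So $\int u^q\,dm\geq M_{n,q}^{1-q}$ if $q>1$, and the reverse inequality holds if $q<1$. This is \eqref{eq:B}.

Finally, if $u\leq A$, then $C_F(v)\leq\min\{1,Av\}$. Now \eqref{eq:moment} gives $\frac n{n+1}(n!/A)^{1/n}\leq n$, which is the case $q=\infty$.

\smallskip
\emph{Step 4: sharpness.} In all three cases $F$ is constant, by rotation invariance. In case (2) we have $u=e^{-|z|^2}$ and $H_1=n$. In cases (1) and (3) put $w:=|z|^2/(1+|z|^2/b)$. Then $\det(\phi_{j\bar k})=(1+|z|^2/b)^{-n-1}$ and $m(w<s)=s^n/n!$ on the range of $w$. It follows that $u=c(1-w/b)^a$, so equality holds. The last assertion follows because $H_q$ decreases in $q$, while $M_{n,q}\to\infty$ as $q$ decreases to $n/(n+1)$.
\end{proof}

\begin{corollary}\label{co:dim}
Let $d$ be the dimension of the space of holomorphic sections of $K_X+L$ of finite norm. Then $d\geq e^{H_q(g)}/M_{n,q}$ for every holomorphic section $g$ with $\|g\|=1$ and every $q>n/(n+1)$, provided that $d$ is finite.
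\end{corollary}

\begin{proof}
Choose a set $Z$ of $d$ points in $X\setminus Y$ on which evaluation is injective. Then $g$ is a normalized minimal extension from $Z$, and $N=d$.
\end{proof}

\begin{remark}
For $\phi=|z|^2$ on $\C^n$, $H_1$ is the Wehrl entropy, and Lieb \cite{Li} proved that $H_1\geq n$ for all unit vectors. Theorem B is a reverse inequality for Bergman kernels which holds in every geometry. Its real analogues are the inverse logarithmic Sobolev inequality of \cite{AKSW} and the $L_p$-affine isoperimetric inequalities of \cite{CF}, with the real Hessian of a convex function in place of $(\phi_{j\bar k})$.

Two known theorems are special cases. Taking $\phi=|z|^2$, $Z=\{0\}$ and $F$ constant, we get $N\geq1$ whenever $e^{-G}$ is not integrable near $0$. This is the inequality of de Fernex-Ein-Musta\c t\u a and Demailly \cite{dFEM,De3}. If $X$ is Fano, $L=-K_X$ and $\phi$ is K\"ahler-Einstein, then $u$ is constant, and $q=\infty$ gives Fujita's bound $(-K_X)^n\leq(n+1)^n$ from \cite{Fu}.
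\end{remark}

\subsection{A sharp extension theorem under a determinant bound}

Let $\phi$ be psh on a pseudoconvex domain $\Omega\subset\C^n$. We use the normalization that is customary for Fock spaces:
$$
\|f\|_p^p:=\Big(\frac p{2\pi}\Big)^n\int_\Omega|f|^pe^{-p\phi/2}\,dV,\qquad \|f\|_\infty:=\operatorname*{ess\,sup}_\Omega|f|e^{-\phi/2}.
$$

\begin{thmC}
Assume that $\det(\phi_{j\bar k})\geq1$ almost everywhere, and let $Z$, $G$, $N$ be as above. Let $0<p<r\leq2$. For every holomorphic function $g$ on $\Omega$ with $\|g\|_r<\infty$, there is a holomorphic function $f$ with $f-g\in H^0(\Omega,\I(G))$ and
\begin{equation}\label{eq:C}
\|f\|_p\leq N^{\frac1p-\frac1r}\,\|g\|_r .
\end{equation}
The constant is optimal for all $n,p,r$ and all positive integers $N$. If $0<p\leq2<r\leq\infty$, the same statement holds with an additional factor $e^{n(\frac12-\frac1r)}$ in \eqref{eq:C}, apart from the optimality.
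\end{thmC}

\begin{proof}
\emph{Step 1: set-up for $r\leq2$.} By exhaustion and Montel's theorem we may assume that $\Omega$ is bounded. We may also assume that $g\notin H^0(\Omega,\I(G))$. Put $W_f:=|f|^2e^{-\phi}$. For $p/2\leq\beta\leq r/2$ define
$$
y_f(\beta):=\frac1\beta\log\Big(\frac{\beta^n}{N\pi^n}\int_\Omega W_f^\beta\,dV\Big),\qquad y(\beta):=\inf\{y_f(\beta):f-g\in H^0(\Omega,\I(G))\}.
$$
By Montel's theorem and Fatou's lemma, $y$ is finite and lower semicontinuous, and the infimum is attained. Inequality \eqref{eq:C} will follow from $y(p/2)\leq y(r/2)$.

\smallskip
\emph{Step 2: the derivative at a minimizer.} Fix $\beta>p/2$ and a minimizer $f$, and put $J:=\int W_f^\beta\,dV$. Following the device of Berndtsson-P\u aun \cite{BP}, consider the weight
$$
\psi:=\beta\phi+(1-\beta)\log|f|^2 .
$$
It is psh because $\beta\leq1$, and $|f|^2e^{-\psi}=W_f^\beta$. For any competitor $h$, H\"older's inequality gives
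$$
J\leq\int W_h^\beta\,dV\leq\Big(\int|h|^2e^{-\psi}\,dV\Big)^\beta J^{1-\beta}.
$$
So $f$ is an $L^2$-minimal extension for the weight $\psi$. The Hessian of $\log|f|^2$ has no absolutely continuous part, and hence $m_\psi=\beta^nm_\phi\geq(\beta/\pi)^ndV$. Thus the probability measure $\nu:=W_f^\beta\,dV/J$ has density at most $(\pi/\beta)^nW_f^\beta/J$ with respect to $m_\psi$. Theorem B with $q=1$ now gives
$$
\beta\int\log W_f\,d\nu+n-\log\frac{\beta^nJ}{N\pi^n}\geq0 .
$$
The left-hand side is $\beta^2$ times the left derivative of $y_f$ at $\beta$. This derivative exists in $(-\infty,\infty]$ by monotone convergence of the difference quotients of $\beta\mapsto W_f^\beta$. Given $\eps>0$, we therefore have
$$
y(\beta-\delta)\leq y_f(\beta-\delta)\leq y(\beta)+\eps\delta\qquad\text{for all small }\delta>0 .
$$
The set of $\beta\in[p/2,r/2]$ with $y(\beta)\leq y(r/2)+\eps(r/2-\beta)$ is closed and non-empty. By the last display, its least element is $p/2$. Letting $\eps\to0$ proves \eqref{eq:C}.

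\smallskip
\emph{Step 3: optimality.} Take $\phi=|z|^2$ on $\C^n$. Let $Z$ consist of $N$ points whose mutual distances tend to infinity, and let $g:=\sum_{x\in Z}e^{z\cdot\bar x-|x|^2/2}$. Then $\|g\|_r^r\to N$, and $|g(x)|e^{-|x|^2/2}\to1$ for $x\in Z$. If $f=g$ on $Z$, apply the submean inequality to $|f(z)e^{-z\cdot\bar x}|^p$ on large disjoint balls centered at the points $x\in Z$. This gives $\liminf\|f\|_p^p\geq N$.

\smallskip
\emph{Step 4: the case $r>2$.} Identify functions with $n$-forms in such a way that $\nu_g=\pi^{-n}W_g\,dV$. This measure is locally finite by H\"older's inequality. Its density with respect to $m$ is $u=W_g/\det(\phi_{j\bar k})$, so $\|u\|_{L^{r/2}(m)}\leq\|g\|_r^2$. Corollary \ref{co:holder} with $\theta=1-2/r$ proves the case $p=2$. Combining it with \eqref{eq:C} proves the case $p<2$.
\end{proof}

\begin{remark}
Taking $g=1$, $p=2$ and $r=\infty$, we obtain
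\begin{equation}\label{eq:kernel}
\phi\geq0\ \text{ and }\ \det(\phi_{j\bar k})\geq1\quad\Longrightarrow\quad K(x,x)\geq(\pi e)^{-n}\ \text{ for all }x\in\Omega .
\end{equation}
The closest earlier estimates known to us concern unweighted kernels. They combine B\l ocki's inequality \cite{Bl1} for bounded psh functions with Herbort's use of the pluricomplex Green function \cite{He}.

Under the stronger hypothesis $(\phi_{j\bar k})\geq\mathrm{Id}$ one has the classical bound $K(x,x)\geq c_ne^{\phi(x)}$. That bound fails under a determinant hypothesis. On $\C^*\times\C$ the weight $\phi=\eps(\log|z_1|^2)^2+|z_1z_2|^2/(2\eps)$ has determinant $1$. At the points with $z_2=0$ and $\log|z_1|^2=1/(4\eps)$, expansion in monomials gives
$$
Ke^{-\phi}=\frac1{2\pi^{5/2}\sqrt\eps}\sum_{k\in\mathbb Z}e^{-(k-1/2)^2/(4\eps)},
$$
which tends to $0$ with $\eps$. This explains why a global norm of $g$ appears in Theorems A and C.
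\end{remark}

\begin{remark}
We do not know the best constant for $r>2$, but in general an exponential factor is needed. For $\phi=|z|^2$ and $G=2n\log|z|^2$ we have $N=2^n$. The function $g=z_1\cdots z_n$ is then minimal, with $\|g\|_2=1$ and $\|g\|_\infty=e^{-n/2}$. So for $p=2$ and $r=\infty$ the factor $e^{n/2}$ cannot be replaced by anything smaller than $(e/2)^{n/2}$. In Corollary \ref{co:holder} with $\theta=1$, projective space shows that $e^n$ is optimal up to a factor $O(\sqrt n)$.
\end{remark}

\section{Hilbert bundles along a ray of weights and proof of the main theorem}

We deform $\phi$ along a ray of weights made from its envelopes with prescribed poles. The slope at infinity of the dual Bergman norms is governed by the multiplier ideal. The initial speed of the ray has a distribution with respect to $m$ that is governed by $N$. Convexity links the two.

The ingredients have the following origins. The rays and their relation to the Monge-Amp\`ere measure are due to Ross-Witt Nystr\"om \cite{RW1,RW2}. Such rays were brought into the Berndtsson-Lempert method by He-Testorf-Wang \cite{HTW}. For Bergman spaces of rank one, the comparison of the two slopes is the mechanism behind \cite{BB,Be,Fu}; as we recall it, it also underlies the proof of Ehrhart's volume conjecture announced by OpenAI in 2026. Our contribution is to apply it to arbitrary sections and weights, and to keep only the distribution of the speed. This yields an estimate that is intrinsic and survives all limits.

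\subsection{Convexity, monotonicity and envelopes}

In this subsection and the next, we work on a Stein manifold with a locally biholomorphic map to $\C^n$, and $L$ is trivial. So sections are functions and, after adding a constant to $\phi$, $\nu_g=|g|^2e^{-\phi}dV$.

\begin{theorem}[Berndtsson \cite{B1}]\label{th:convex}
Let $\Omega$ be such a manifold. Let $\phi_t$, $t\in\R$, be weights on $\Omega$ such that $(\tau,z)\mapsto\phi_{\re\tau}(z)$ is psh and each $\phi_t-\phi_0$ is bounded. Let $\xi$ be a finite linear combination of derivatives at points, not identically zero on the Bergman space. Let $\|\xi\|_t$ be its dual norm for the weight $\phi_t$. Then $\log\|\xi\|_t^2$ is convex in $t$.
\end{theorem}

\begin{proof}
We recall the argument. Pass to relatively compact Stein subdomains, take convolutions, and add small positive strictly psh functions. By Montel's theorem and Fatou's lemma, the resulting dual norms converge to $\|\xi\|_t$. So we may assume that the weights are smooth up to the boundary and strictly psh in $z$.

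Let $F$ represent $\xi$ for the weight $\phi_t$, let $P$ be the Bergman projection, and put $k(t):=\|\xi\|_t^2$. Differentiating $\xi(g)=\int g\bar Fe^{-\phi_t}dV$ gives $\dot F=P(\dot\phi F)$. Hence
$$
k'=\langle\dot\phi F,F\rangle,\qquad k''=\langle\ddot\phi F,F\rangle-\|\dot\phi F\|^2+2\|P(\dot\phi F)\|^2 .
$$
Plurisubharmonicity means that $|\dbar\dot\phi|^2_{i\partial\dbar\phi_t}\leq\ddot\phi$. So H\"ormander's estimate gives $\|\dot\phi F\|^2-\|P(\dot\phi F)\|^2\leq\langle\ddot\phi F,F\rangle$. Thus $k''\geq\|P(\dot\phi F)\|^2\geq(k')^2/k$.
\end{proof}

The slope at infinity comes from the following special case of the monotonicity theorem.

\begin{theorem}[Nguyen-Wang {\cite[Theorem A]{NW}}]\label{th:NW}
Let $\phi$ and $\Gamma\leq0$ be psh on $\Omega$, and let $0\leq\alpha<\lambda$. For every holomorphic $g$ with $\|g\|<\infty$ and every $t\geq0$,
$$
\inf\{\|f\|^2:f-g\in H^0(\Omega,\I(\phi+\alpha\Gamma))\}\leq e^{\alpha t}\int_\Omega|g|^2e^{-\phi-\lambda\max\{\Gamma+t,0\}}\,dV .
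$$
\end{theorem}

\begin{definition}\label{de:regular}
We call the data $(\Omega,\phi,G)$ regular if the following conditions hold:
\begin{enumerate}
\item $\Omega=\{\rho<0\}$ is a relatively compact, smoothly bounded domain containing $Z$, and $\rho$ is smooth and strictly psh near $\overline\Omega$;
\item $\phi$ is smooth and psh near $\overline\Omega$;
\item near each $x\in Z$ we have $G=c_x\log|h_x|^2$, where $c_x>0$ and $h_x$ is a holomorphic map to $\C^n$ with an isolated zero at $x$.
\end{enumerate}
\end{definition}

\begin{lemma}[The envelope lemma]\label{le:env}
For regular data there are a constant $B\geq0$ and psh functions $\Gamma\leq0$ and $\psi_s$, $s\geq0$, on $\Omega$ with the following properties. The function $\Gamma$ is locally bounded outside $Z$, and $n\Gamma-G$ is bounded near $Z$. Moreover $\psi_0=\phi$, and
\begin{equation}\label{eq:env}
\psi_s\leq\phi,\qquad\psi_s\leq\phi+s\Gamma+B(1+s),\qquad m(\{\psi_s<\phi\})\leq\frac{Ns^n}{n!}.
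\end{equation}
\end{lemma}

The proof is given in section 4.

\subsection{Proof of the main theorem for regular data}\label{ss:regular}

Let the data be regular, and let $g$ be holomorphic on $\Omega$ with $\|g\|<\infty$. We prove \eqref{eq:A} on $\Omega$. Let $F$ be the minimal extension of $g$; we may assume that $F\neq0$. The functional $\xi:=\langle\cdot,F\rangle$ vanishes on the sections of $\I(G)$, so it depends only on a finite jet along $Z$. It satisfies
\begin{equation}\label{eq:xi}
\xi(g)=\|\xi\|_0^2=\|[g]\|^2,\qquad|\xi(h)|\leq\|\xi\|_0\,\|[h]\|\ \text{ for all }h .
\end{equation}

Fix $\delta>0$ and a multiple $\lambda>n$ of $\delta$. Put $\Lambda:=\{0,\delta,2\delta,\dots,\lambda\}$ and
$$
\phi_t:=\max_{s\in\Lambda}\,(\psi_s+st),\qquad\mu:=\max\{s\in\Lambda:\psi_s=\phi\}.
$$
Then $\phi\leq\phi_t\leq\phi+\lambda\max\{t,0\}$, and Theorem \ref{th:convex} applies. For $t\geq0$, the definition of $\mu$ and \eqref{eq:env} give
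\begin{equation}\label{eq:sandwich}
\phi+t\mu\leq\phi_t\leq\phi+\lambda\max\{\Gamma+t,0\}+B(1+\lambda).
\end{equation}
We have $\I(\phi+n\Gamma)=\I(G)$. So Theorem \ref{th:NW} with $\alpha=n$ and the upper bound in \eqref{eq:sandwich} give
\begin{equation}\label{eq:growth}
\|[h]\|^2\leq B'e^{nt}\int_\Omega|h|^2e^{-\phi_t}\,dV\qquad\text{for all $h$ and all $t\geq0$},
\end{equation}
where $B'$ depends on neither $h$ nor $t$. By \eqref{eq:xi}, the convex function $\log\|\xi\|_t^2-nt$ is bounded above on $[0,\infty)$. It is therefore non-increasing, and $\|\xi\|_t^2\leq e^{nt}\|\xi\|_0^2$. Evaluating $\xi$ on $g$ and using the lower bound in \eqref{eq:sandwich}, we find that
\begin{equation}\label{eq:key}
\|[g]\|^2\leq e^{nt}\int_\Omega e^{-t\mu}\,d\nu_g=t\int_0^\infty e^{t(n-s)}\,\nu_g(\{\mu\leq s\})\,ds .
\end{equation}
Let $0\leq s<\lambda$, and let $s'\leq s+\delta$ be the first point of $\Lambda$ that is larger than $s$. Then $\{\mu\leq s\}\subset\{\psi_{s'}<\phi\}$. By \eqref{eq:env},
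$$
\nu_g(\{\mu\leq s\})\leq C_g\big(N(s+\delta)^n/n!\big).
$$
Hence the right-hand side of \eqref{eq:key} is at most
$$
e^{t\delta}\,t\int_0^\infty e^{t(n-s)}C_g(Ns^n/n!)\,ds+e^{t(n-\lambda)}\|g\|^2 .
$$
Letting $\lambda\to\infty$ and then $\delta\to0$ proves \eqref{eq:A}.

\subsection{Proof of the main theorem in general}

\emph{Step 1: the manifold.} Since $\phi$ is locally bounded above, holomorphic sections of finite norm extend across proper analytic subsets. Such subsets are null sets for $m$ and $\nu_g$. By \eqref{eq:S}, we may therefore assume that $X$ is Stein. Choose a section of $L$ that has no zero on $Z$, and a holomorphic map $X\to\C^n$ whose Jacobian has no zero on $Z$. After removing the two zero divisors, $X$ is still Stein, $L$ is trivial, and the map is locally biholomorphic.

\smallskip
\emph{Step 2: the singularity.} Fix an integer $k\geq2$ and put $k':=k/(k-1)$. Discard the points $x\in Z$ at which $\I(kG)_x=\Oo_x$; there $\I(G)_x=\Oo_x$ as well. At each remaining point choose generators $f_i$ of $\I(kG)_x$, and put $G_k:=\frac1k\log\sum|f_i|^2$. Demailly's approximation theorem \cite{De2} gives $G\leq G_k+O(1)$ near $x$. By his comparison theorem \cite[III.7]{De1}, a less singular function has smaller Monge-Amp\`ere mass at $x$. Thus $(dd^cG_k)^n(\{x\})\leq(dd^cG)^n(\{x\})$. Young's inequality gives
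$$
e^{-G}=e^{G_k-G}e^{-G_k}\leq\sum|f_i|^2e^{-kG}+e^{-k'G_k},
$$
so $\I(k'G_k)\subset\I(G)$. The ideal $(f_i)$ has finite colength, and hence it has a reduction generated by $n$ elements \cite{NR}. These form a map $h_x$ with $\log|h_x|^2=kG_k+O(1)$.

So $G':=\frac{k'}k\log|h_x|^2$ satisfies condition (3) of Definition \ref{de:regular}. We have $\I(G')\subset\I(G)$, and the normalized mass of $G'$ is at most $(k')^nN$. Note that $C_g(cv)\leq c\,C_g(v)$ for $c\geq1$, as one sees by replacing $\chi$ with $\chi/c$. Thus Theorem A for $G'$ implies Theorem A for $G$ up to the factor $(k')^n$, which tends to $1$ as $k\to\infty$. We may therefore assume that (3) holds.

\smallskip
\emph{Step 3: the weight.} Exhaust $X$ by domains $\Omega$ as in condition (1). Restricting to $\Omega$ decreases $C_g$. By Montel's theorem and Fatou's lemma, it is thus enough to prove \eqref{eq:A} on a fixed $\Omega$. There $\nu_g(\Omega)<\infty$, since $g$ is a section of $\I(\phi)$.

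Let $\phi_j$ be standard convolutions of $\phi$, defined near $\overline\Omega$ and decreasing to $\phi$. By Lebesgue's differentiation theorem for measures, the density $D_j$ of $m_{\phi_j}$ converges almost everywhere to the density $D$ of $m$. Let $C_j$ be the concentration function of $g$ on $\Omega$ for the weight $\phi_j$. We claim that
\begin{equation}\label{eq:usc}
\limsup_{j\to\infty}C_j(v)\leq C_g(v).
\end{equation}
Take functions $\chi_j$ that are extremal for $C_j(v)$ up to $1/j$. Pass to a subsequence that realizes the upper limit and along which $\chi_j\to\chi$ weak-$*$ in $L^\infty(\Omega)$. For each $T>0$, $\min\{D_j,T\}$ converges to $\min\{D,T\}$ in $L^1(\Omega)$. Hence
$$
\int_\Omega\chi\min\{D,T\}\,dV=\lim_j\int_\Omega\chi_j\min\{D_j,T\}\,dV\leq v,
$$
and so $\int\chi\,dm\leq v$. Moreover $\int\chi_j|g|^2e^{-\phi_j}dV\leq\int\chi_j\,d\nu_g\to\int\chi\,d\nu_g$. This proves \eqref{eq:usc}.

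By section \ref{ss:regular}, \eqref{eq:A} holds for each $\phi_j$. A subsequence of the corresponding minimal extensions converges locally uniformly to an extension of $g$. Since $C_j\leq\nu_g(\Omega)$, Fatou's lemma applies on both sides. Together with \eqref{eq:usc}, it gives \eqref{eq:A} for $\phi$. This proves Theorem A. \qed

\section{Proof of the envelope lemma}

We use the Bedford-Taylor theory \cite{BT} and its extension to psh functions with isolated poles \cite[Chapter III]{De1}.

\begin{proof}[Proof of Lemma \ref{le:env}]
Put $\gamma:=G/n$. Then $(dd^c\gamma)^n(Z)=N$, and $(dd^c\gamma)^n=0$ on a punctured neighborhood of $Z$. Let $\vartheta$ be a cut-off function that equals $1$ near $Z$ and is supported in a small neighborhood on which $\gamma<0$. For large $A$, the function $\Gamma:=\vartheta\gamma+A\rho$ is negative and psh. It is smooth on $\overline\Omega\setminus Z$ and vanishes on $\partial\Omega$. Define
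$$
\psi_s:=\sup\{v\ \text{psh on }\Omega:\ v\leq\phi,\ \ v\leq s\gamma+O(1)\text{ near }Z\}.
$$
Then $\psi_0=\phi$ and $\phi+s\Gamma\leq\psi_s\leq\phi$. From now on let $s>0$.

\smallskip
\emph{Step 1: the upper bound.} Each $x\in Z$ has a small neighborhood $W$, independent of $s$, on whose boundary $\gamma$ equals a constant $\gamma_0$. Let $v$ be a competitor and let $0<s'<s$. The inequality
$$
v\leq\max_{\overline\Omega}\phi+s'(\gamma-\gamma_0)
$$
holds on $\partial W$ and near $x$. It holds on all of $W$, because $\gamma$ is maximal outside $x$. Let $s'\to s$, and recall that $\Gamma$ is bounded outside the sets $W$. We obtain $v\leq\phi+s\Gamma+B(1+s)$ on $\Omega$, with $B$ independent of $v$ and $s$. Consequently the upper semicontinuous regularization of $\psi_s$ is itself a competitor. So $\psi_s$ is psh, and it satisfies the first two inequalities in \eqref{eq:env}.

\smallskip
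\emph{Step 2: the mass of $\psi_s$.} Since $\psi_s-s\gamma$ is bounded near $Z$, Demailly's comparison theorem gives $(dd^c\psi_s)^n(Z)=Ns^n$. Each point of the open set $\{\psi_s<\phi\}\setminus Z$ is the center of a closed ball, disjoint from $Z$, on which $\sup\psi_s<\inf\phi$. The balayage of $\psi_s$ on this ball is still a competitor, so it equals $\psi_s$. Hence $(dd^c\psi_s)^n=0$ on $\{\psi_s<\phi\}\setminus Z$.

\smallskip
\emph{Step 3: the mass of $\phi$.} For $\eps>0$, the open set $U:=\{\psi_s<\phi-\eps\}$ contains $Z$. It is relatively compact in $\Omega$, because $\psi_s\geq\phi+s\Gamma$. For large $T$, the bounded psh function $\psi':=\max\{\psi_s,-T\}$ differs from $\psi_s$ only on a compact subset of $U$, and $U=\{\psi'<\phi-\eps\}$. The comparison principle, Stokes' theorem and Step 2 give
$$
\int_U(dd^c\phi)^n\leq\int_U(dd^c\psi')^n=\int_U(dd^c\psi_s)^n=Ns^n .
$$
Letting $\eps\to0$ gives the last inequality in \eqref{eq:env}.
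\end{proof}

\section{The equality case and subschemes of positive dimension}

\subsection{A characterization of flat space}

\begin{theorem}\label{th:rigid}
Assume that $\phi$ is smooth and that $\omega:=i\partial\dbar\phi$ is a complete K\"ahler metric. Let $x$ be a point at which the Bergman kernel does not vanish, and assume \eqref{eq:S} for $Z=\{x\}$. Let $F$ be the normalized Bergman kernel at $x$. Then $H_1(F)=n$ if and only if $(X,\omega)$ is holomorphically isometric to flat $\C^n$.
\end{theorem}

\begin{proof}
In the flat case we may take $x=0$ and trivialize $L$ so that $\phi=|z|^2$. Then $H_1(F)=n$.

Conversely, assume that $H_1(F)=n$. Put $\nu:=\nu_F$ and $\Delta:=\phi^{j\bar k}\partial_j\partial_{\bar k}$. Let $(\cdot,\cdot)$ be the pointwise inner product on $K_X+L$ for which $u=|F|^2$. Let $\langle\cdot,\cdot\rangle$ be its integral with respect to $m$, and let $P$ be the Bergman projection. Put $w:=-\log u$, with $wF:=0$ at the zeros of $F$. Let $\Psi$ be as in \eqref{eq:Psi1}. By completeness, there are compactly supported cut-off functions $\chi$ that increase to $1$ with $\sup|\partial\chi|\to0$.

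\smallskip
\emph{Step 1: the law of $w$.} Equality must hold throughout the proof of Theorem B. So $u\leq1$, and for almost every $s$ the value $y=e^{-s}$ maximizes the right-hand side of \eqref{eq:dual} with $v=s^n/n!$. Taking one-sided derivatives in $y$ gives $m(w<s)\leq s^n/n!\leq m(w\leq s)$. Hence $w$ has the law $s^{n-1}e^{-s}ds/(n-1)!$ under $\nu$. In particular,
\begin{equation}\label{eq:gamma}
\int w\,d\nu=n,\qquad\int w^2\,d\nu=n^2+n .
\end{equation}
We can thus write $P(wF)=nF+F^\perp$, where $F^\perp$ is holomorphic and orthogonal to $F$.

\smallskip
\emph{Step 2: the Euler-Lagrange equation.} Let $\eta$ be real, smooth and compactly supported. For small $|\eps|$ the weight $\phi+\eps\eta$ is psh. Its Monge-Amp\`ere measure is $j_\eps m$, where $j_\eps=1+\eps\Delta\eta+O(\eps^2)$, and $j_\eps=1$ outside the support of $\eta$. Its normalized Bergman kernel $F_\eps$ at $x$ is a positive multiple of $(Pe^{-\eps\eta})^{-1}F$, the inverse being taken on the Bergman space. Put $U_\eps:=F_\eps e^{-\eps\eta/2}j_\eps^{-1/2}$. In $L^2(m)$ we have $U_\eps=F+\eps\dot U+O(\eps^2)$, where
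$$
\dot U=P(\eta F)-\frac12\Big(\int\eta\,d\nu+\eta+\Delta\eta\Big)F .
$$
By \eqref{eq:Psi}, $\int\Psi(|U_\eps|^2)j_\eps\,dm\leq n+1$, with equality at $\eps=0$.

The function $\zeta\mapsto\Psi(|\zeta|^2)+2|\zeta|^2$ is convex on $\C$, since its radial profile is increasing and convex. Therefore
$$
\Psi(|U_\eps|^2)\geq\Psi(u)+2\re(U_\eps-F,wF)-2|U_\eps-F|^2 .
$$
Since $\Psi$ is bounded and continuous, it follows that
$$
0\geq\eps\Big(2\re\langle\dot U,wF\rangle+\int\Psi(u)\Delta\eta\,dm\Big)+o(\eps).
$$
So the bracket vanishes. We insert $\dot U$ and use $\Psi(u)=u+wu$. As $\eta$ is arbitrary, we obtain
\begin{equation}\label{eq:EL}
\Delta u=\Theta:=(w-n)u-2\re(F^\perp,F).
\end{equation}

\smallskip
\emph{Step 3: $F^\perp=0$.} By \eqref{eq:gamma}, both $\Theta$ and $w\Theta$ are $m$-integrable. Their integrals are $0$ and $n-2\|F^\perp\|^2$. Put $w_T:=\min\{w,T\}$, and test \eqref{eq:EL} against $\chi^2(w_T-T)$, which vanishes near the zeros of $F$. This gives
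$$
\int\chi^2|\partial w_T|^2\,d\nu+2\re\int\chi\,(w_T-T)\,(\partial\chi,\partial w_T)_\omega\,d\nu=\int\chi^2(w_T-T)\,\Theta\,dm .
$$
By the Cauchy-Schwarz inequality, the first term stays bounded and the second tends to $0$ as $\chi\to1$. Hence $\int|\partial w_T|^2d\nu=\int w_T\Theta\,dm$. Letting $T\to\infty$, we get
$$
\int|\partial w|^2\,d\nu=n-2\|F^\perp\|^2 .
$$
On the other hand, apply H\"ormander's estimate on complete K\"ahler manifolds \cite[Chapter VIII]{De1} to $w_TF$, and let $T\to\infty$. This gives
$$
n-\|F^\perp\|^2=\|wF-P(wF)\|^2\leq\int|\partial w|^2\,d\nu .
$$
So $F^\perp=0$. Outside the zeros of $F$ we now have
\begin{equation}\label{eq:w}
\Delta w=|\partial w|^2+n-w,\qquad\text{and}\qquad\int|\partial w|^2\,d\nu=n .
\end{equation}
Suppose that $F$ has zeros. Near a regular point of its zero set, $w$ is the sum of $-\ell\log|z_1|^2$ and a smooth function, for some $\ell\geq1$. There $\Delta w$ is bounded, while $|\partial w|^2-w\to\infty$. This contradicts \eqref{eq:w}. Hence $F$ has no zeros, and $w$ is smooth.

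\smallskip
\emph{Step 4: flatness.} By the definition of $u$, the Ricci tensor of $\omega$ is $R_{j\bar k}=\phi_{j\bar k}-w_{j\bar k}$. We use covariant derivatives in a unitary frame and sum over repeated indices. The Ricci identity and \eqref{eq:w} give
$$
\nabla_{\bar k}w_{jk}=(\Delta w)_j+R_{j\bar k}w_k,\qquad\nabla_kw_{j\bar k}=(\Delta w)_j=w_{jk}w_{\bar k}-R_{j\bar k}w_k .
$$
Therefore
\begin{equation}\label{eq:div}
\nabla_{\bar k}(w_{jk}e^{-w})=0,\qquad\nabla_k(R_{j\bar k}e^{-w})=-w_{jk}w_{\bar k}e^{-w}.
\end{equation}
Put $\delta_\chi:=(\int|\partial\chi|^2|\partial w|^2d\nu)^{1/2}$, which tends to $0$. Testing the first identity against $\chi^2w_{\bar j}$ gives $\int\chi^2|w_{jk}|^2d\nu\leq4\delta_\chi^2$. Thus $w_{jk}=0$.

Now test the second identity against $\chi^2w_{\bar j}$. We have $R_{j\bar k}w_{k\bar j}=R_{j\bar j}-|R_{j\bar k}|^2$ and $R_{j\bar j}=n-\Delta w=w-|\partial w|^2$. Hence
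$$
\int\chi^2|R_{j\bar k}|^2\,d\nu\leq\int\chi^2(w-|\partial w|^2)\,d\nu+2\delta_\chi\Big(\int\chi^2|R_{j\bar k}|^2\,d\nu\Big)^{1/2}.
$$
The first term on the right tends to $n-n=0$. So $R_{j\bar k}=0$, that is, $w_{j\bar k}=\phi_{j\bar k}$. The real Hessian of $w$ is therefore a positive constant multiple of the metric. By Tashiro's theorem \cite{Ta}, a complete manifold with such a function is Euclidean. Since the complex structure is parallel, $X$ is flat $\C^n$.
\end{proof}

\subsection{Subschemes of positive dimension}

On a projective manifold with a smooth weight, the proof of Theorem A applies to every subscheme. The polynomial $Ns^n/n!$ is replaced by a volume function. Let $\mathfrak a\neq0$ be a coherent ideal sheaf, let $\pi:X'\to X$ be a log resolution with $\mathfrak a\cdot\Oo_{X'}=\Oo(-E)$, and put
$$
v(s):=\frac{L^n-\vol(\pi^*L-sE)}{n!}.
$$

\begin{theorem}\label{th:proj}
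Let $X$ be projective, let $L$ be ample, and let $\phi$ be smooth and psh. Fix $c>0$, and define $\|[g]\|$ by means of the ideal $\I(c\log|\mathfrak a|^2)$. Then for all $g\in H^0(X,\Oo(K_X+L))$ and all $t>0$,
$$
\|[g]\|^2\leq t\int_0^\infty e^{t(c-s)}\,C_g(v(s))\,ds .
$$
In particular, $\int_0^\infty(1-C_F(v(s)))\,ds\leq c$ for every normalized minimal extension $F$.
\end{theorem}

\begin{proof}
Suppose that $\pi^*L-sE$ is big. Let $\psi_s$ be the largest psh metric on $L$ with $\psi_s\leq\phi$ and $dd^c\pi^*\psi_s\geq s[E]$. Locally $\psi_s\leq\phi+s\log|\mathfrak a|^2+O(1)$. The current $dd^c\pi^*\psi_s-s[E]$ has minimal singularities in its class. So the non-pluripolar Monge-Amp\`ere measure of $\psi_s$ has total mass $\vol(\pi^*L-sE)$, by \cite{BEGZ}. Since $\psi_s$ is the envelope of its own singularity type below $\phi$, this measure is at most $\mathbf 1_{\{\psi_s=\phi\}}(dd^c\phi)^n$, by \cite[Theorem 3.8]{DDL}. Hence
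$$
m(\{\psi_s<\phi\})\leq v(s).
$$
If $\pi^*L-sE$ is not big, put $\psi_s:=-\infty$; the same inequality then holds trivially.

Define $\phi_t$ and $\mu$ as in section \ref{ss:regular}, now with $\lambda>c$. Cover $X$ by finitely many small coordinate balls $B_i$, with generators of $\mathfrak a$ chosen so that $\Gamma_i:=\log|\mathfrak a|^2\leq0$ on $B_i$. On $B_i$ we have $\phi_t\leq\phi+\lambda\max\{\Gamma_i+t,0\}+O(1)$, uniformly for $t\geq0$. Let $\|[h]\|_i^2$ be the minimal integral on $B_i$. Theorem \ref{th:NW} with $\alpha=c$ gives
$$
\sum_i\|[h]\|_i^2\leq B'e^{ct}\int_Xi^{n^2}h\wedge\bar h\,e^{-\phi_t}.
$$
The left-hand side is a Hermitian form on the finite-dimensional space $H^0(X,\Oo(K_X+L))$. Sections of a coherent ideal are closed under locally uniform limits, so this form has the same null space as $\|[h]\|^2$. The two forms are therefore equivalent, and \eqref{eq:growth} holds with $c$ in place of $n$.

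Theorem \ref{th:convex} applies on the complement of a suitable ample divisor. There the Bergman space is still $H^0(X,\Oo(K_X+L))$, and every functional on it is a combination of point evaluations. The rest of section \ref{ss:regular} now goes through with $c$ and $v(s)$ in place of $n$ and $Ns^n/n!$. The last assertion follows by letting $t\to0$, as in the proof of Theorem B.
\end{proof}

\begin{remark}
Suppose that $L=-K_X$ and that $\phi$ is K\"ahler-Einstein. Then the last assertion reads
$$
\int_0^\infty\vol(\pi^*L-sE)\,ds\leq\operatorname{lct}(\mathfrak a)\,L^n,
$$
which is the stability inequality of Berman and Fujita \cite{Be,Fu}. Theorem \ref{th:proj} shows that a form of this inequality holds for every minimal $L^2$-extension and every smooth psh weight. We have not obtained a version for subschemes of positive dimension in non-compact manifolds. Nor have we determined the equality cases of Theorem B for $q\neq1$.
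\end{remark}

\end{document}
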